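\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\e{\epsilon}
\def\hd{\hat d}
\def\K{\mathcal{K}}
\def\cS{\mathcal{S}}
\def\cG{\mathcal{G}}
\def\ff{\mathfrak{f}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fn{\mathfrak{n}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Bi-Lipschitz embedding of tame metric spaces]{Bi-Lipschitz embedding of tame metric spaces and sub-Riemannian manifolds into Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30L05; Secondary 53C17, 03C64}
\keywords{bi-Lipschitz embedding, sub-Riemannian manifold, Grushin space, homogeneous group, o-minimal structure}

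\begin{abstract}
We characterize the tame metric spaces that admit a bi-Lipschitz embedding into a Euclidean space. Tame spaces include all semialgebraic metric spaces and all compact real-analytic sub-Riemannian manifolds. For a doubling tame space, the only obstruction is a homogeneous group with noncentral first layer inside a weak tangent. Consequently, the Lang--Plaut problem has a positive answer for tame spaces, every doubling tame surface embeds, and the embeddability of a compact analytic sub-Riemannian manifold is equivalent to a condition on Lie brackets.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{analytic sub-Riemannian manifold} is a connected real-analytic manifold $M$ together with analytic vector fields $X_1,\dots,X_m$ whose brackets of length at most some $\ell\geq2$ span every tangent space. Its distance is
\[ d(x,y)=\inf\Big\{\int_0^1|c(t)|\,dt \;:\; \gamma'=\sum_i c_iX_i(\gamma),\ \gamma(0)=x,\ \gamma(1)=y\Big\}. \]
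The rank of the vector fields may vary from point to point. The two simplest non-Riemannian examples are the Heisenberg group, given by $\partial_x$ and $\partial_y+x\partial_z$, and the Grushin plane, given by $\partial_x$ and $x\partial_y$.

These examples lie on opposite sides of the bi-Lipschitz embedding problem, which asks which metric spaces are bi-Lipschitz equivalent to subsets of some $\R^n$; see \cite{Semmes99}. Such a space must be doubling, and by Assouad's theorem \cite{Assouad} every snowflake of a doubling space embeds. The Heisenberg group is doubling but does not embed \cite{Pansu,Semmes}, whereas Seo \cite{Seo} proved that the Grushin plane does. Wu \cite{Wu} found the optimal target dimension, and Romney and Vellis \cite{RV} did the same for the generalized Grushin planes. Further positive results concern higher-dimensional and conformal Grushin spaces \cite{Wu2,Romney} and certain surfaces in the Heisenberg group \cite{CLVZ}. They treat particular families of spaces and leave open what separates the two kinds of behavior in general.

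In this paper we answer this question for all compact analytic sub-Riemannian manifolds, and in fact for a much larger class of spaces.

\begin{thm}\label{thm:main}
For a tame metric space $X$ the following are equivalent.
\begin{enumerate}
\item $X$ admits a bi-Lipschitz embedding into some $\R^n$.
\item $X$ is doubling and admits a bi-Lipschitz embedding into a uniformly convex Banach space.
\item $X$ is doubling, and no weak tangent of $X$ contains a bi-Lipschitz copy of a twisted homogeneous group of dimension at most $\dim X$.
\end{enumerate}
\end{thm}

We call $(X,d)$ \emph{tame} if $X\subset\R^N$ and $d\leq\hd\leq\kappa d$ for a constant $\kappa$ and a function $\hd$ on $X\times X$, where $X$ and $\hd$ are definable in a polynomially bounded o-minimal structure (Section \ref{sec:definable}). For instance, they may be semialgebraic or globally subanalytic. By $\dim X$ we mean the largest dimension of a submanifold of $\R^N$ contained in $X$. Examples are the generalized Grushin planes, the semialgebraic subsets of Carnot groups, and the compact subanalytic subsets of analytic sub-Riemannian manifolds. A \emph{weak tangent} of $X$ is a complete pointed Gromov--Hausdorff limit of spaces $(X,d/r_i,x_i)$, with arbitrary $r_i>0$ and $x_i\in X$.

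A \emph{homogeneous group} is a simply connected Lie group whose Lie algebra has a grading $\fg=\bigoplus_{w\geq1}V_w$ by real weights, $[V_w,V_{w'}]\subset V_{w+w'}$. It carries a continuous left-invariant metric that is multiplied by $t$ under the dilation $\delta_t$, which acts on $V_w$ by $t^w$. We call the group \emph{twisted} if $[V_1,\fg]\neq0$. The smallest examples are the Heisenberg groups with weights $(1,w,w+1)$, $w\geq 1$.

Lang and Plaut \cite{LP} asked whether every doubling subset of Hilbert space embeds into some $\R^n$. A negative answer is given in the recent preprint \cite{OpenAI}. By the implication (2)$\Rightarrow$(1), the answer is positive for tame spaces. Since nilpotent Lie groups of dimension at most two are abelian, we also obtain the following.

\begin{cor}\label{cor:surfaces}
Every doubling tame space of dimension at most $2$ admits a bi-Lipschitz embedding into some $\R^n$. In particular, so does every compact subanalytic set of dimension at most $2$ in an analytic sub-Riemannian manifold.
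\end{cor}

This covers all compact analytic almost-Riemannian surfaces. It also covers all compact analytic surfaces in the Heisenberg group, whatever their characteristic points; special surfaces with such points were treated in \cite{CLVZ}. Without tameness the corollary is false, even for metrics on the plane \cite{Laakso}.

For sub-Riemannian manifolds, condition (3) becomes algebraic. Let $\ff$ be the free nilpotent Lie algebra of step $\ell$ on $m$ generators, and let $\ff_1$ be the span of the generators. Let $e_{x,t}\colon\ff\to T_xM$ be the linear map that sends a bracket of $j\leq\ell$ generators to $t^j$ times the corresponding bracket of the $X_i$ at $x$. Let $\cG_x$ be the set of limits, in the Grassmannian of $\ff$, of subspaces $\ker e_{x_i,t_i}$ with $x_i\to x$ and $t_i\to0^+$. These limits are subalgebras \cite{Mohsen}. We write $\fn(\fh)$ for the normalizer of $\fh$ in $\ff$.

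\begin{thm}\label{thm:subriem}
Let $M$ be an analytic sub-Riemannian manifold. Every compact subset of $M$ admits a bi-Lipschitz embedding into some Euclidean space if and only if
\begin{equation}\label{eq:bracket}
[\fn(\fh)\cap\ff_1,\ \fn(\fh)]\subset\fh
\end{equation}
for every $x\in M$ and every dilation-invariant $\fh\in\cG_x$.
\end{thm}

\begin{cor}\label{cor:subriem}
Let $M$ be an analytic sub-Riemannian manifold.
\begin{enumerate}
\item If $M$ is a domain in $\R^m$ and $X_j=\lambda_j\partial_{x_j}$ for analytic functions $\lambda_1,\dots,\lambda_m$, then every compact subset of $M$ embeds into some $\R^n$.
\item If $M$ is compact and $\dim M=3$, then $M$ embeds into some $\R^n$ if and only if the Heisenberg group is not a weak tangent of $M$.
\end{enumerate}
\end{cor}

In dimension four it no longer suffices to ask whether a nonabelian group is a weak tangent. For an integer $w\geq1$, consider on $\R^4$ the fields
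\[ \partial_t,\qquad \partial_x,\qquad t^{w-1}(\partial_y+x\partial_z),\qquad t^w\partial_z. \]
The metric is Riemannian off $\{t=0\}$. It is invariant under the Heisenberg translations in $(x,y,z)$ and homogeneous for the weights $(1,1,w,w+1)$. Hence its only weak tangents are the space itself and Euclidean $\R^4$. However, $\{t=0\}$ is a twisted group, so the space does not embed.

Our proof gives no useful bound on the target dimension, and so it does not recover the sharp dimensions of \cite{Wu,RV}. We make no claim about vector fields that are only $C^\infty$.

\subsection{Outline of the proof of Theorem \ref{thm:main}.}
The main implication is (3)$\Rightarrow$(1). We prove it in Section \ref{sec:proof} by induction on the dimension. By Seo's theorem, it suffices to find a set $Y$ of smaller dimension such that the Whitney balls of $X\setminus Y$ embed uniformly. Section \ref{sec:charts} reduces this to metrics on a cube that are H\"older equivalent to the Euclidean one.

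Such metrics are embedded in Section \ref{sec:embedding}. Away from boundedly many exceptional scales, their balls are close to balls in homogeneous groups, and by (3) each of these groups is the product of a Euclidean space and a snowflake. Tameness makes the error decay like a power of the ratio to the nearest exceptional scale, so the errors are summable. The snowflake directions are then separated by a sum over scales, and the Euclidean directions by one map for each gap between exceptional scales. Theorem \ref{thm:subriem} and Corollary \ref{cor:subriem} are proved in Section \ref{sec:subriem}. Three lemmas on definable functions are proved in the Appendix.

The summation over scales is Assouad's, and our polynomial coordinates play the role of the scaling maps of Nagel, Stein and Wainger \cite{NSW}. That unique tangents are generically groups appears in the work of Le Donne \cite{LD}. The necessity of (3) is a variant of the Pansu--Semmes argument, close to the splitting theorem of David and Eriksson-Bique \cite{DEB}. Definable metric spaces were studied by Walsberg \cite{Walsberg}, and the inner metrics of compact semialgebraic sets were embedded by Birbrair and Mostowski \cite{BM}.

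\section{Preliminaries}

From now on, a space \emph{embeds} if it admits an $L$-bi-Lipschitz map into $\R^n$ for some $L$ and $n$. A family of spaces \emph{embeds uniformly} if one pair $L,n$ works for all its members. The notation $a\lesssim b$ means $a\leq Cb$, and $a\simeq b$ means $a\lesssim b\lesssim a$. When a family is under discussion, all constants are independent of its parameter. A subscript, as in $\lesssim_A$, allows a further dependence. Cubes are open with sides parallel to the axes, $\frac12Q$ is the concentric half of $Q$, and $x_{<j}=(x_1,\dots,x_{j-1})$.

\subsection{Euclidean embeddings}
We use three facts. In each, the constant and dimension of the resulting embedding depend only on the data.
\begin{enumerate}
\item[(E1)] A union of two sets that embed also embeds \cite[Theorem 3.2]{LP}.
\item[(E2)] Let $Z$ be doubling, $Y\subset Z$ closed and nonempty, and $0<c<1$. If $Y$ embeds and the balls $B(x,c\dist(x,Y))$, $x\in Z\setminus Y$, embed uniformly, then $Z$ embeds. This is Seo's theorem \cite{Seo}, in the form that follows from \cite[Theorem 2.2 and Lemma 2.5]{Romney}.
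\item[(E3)] A separable space embeds if its finite subsets embed uniformly. This follows by a diagonal argument.
\end{enumerate}
The next constructions are standard.

\begin{lem}\label{lem:tools}
Let $Z$ be doubling and $t>0$. The constants and target dimensions below depend only on the doubling constant and on $n$.
\begin{enumerate}
\item[(a)] There is a map $f$ from $Z$ to a Euclidean space, with Lipschitz constant $\lesssim1$ and $|f|\lesssim t$, such that $|f(y)-f(y')|\gtrsim t$ whenever $t/2\leq d(y,y')\leq t$. Doubling is needed here only at scales comparable to $t$.
\item[(b)] Let $P$ be a maximal $t$-separated set, and for $x\in P$ let $f_x\colon B(x,4t)\to\R^n$ satisfy $|f_x|\leq h$. There is a map $f$ from $Z$ to a Euclidean space with $|f|\lesssim h$ such that, whenever $d(y,y')\leq t$,
\begin{align*}
|f(y)-f(y')|&\geq\max\{|f_x(y)-f_x(y')|:d(x,y)\leq t\},\\
|f(y)-f(y')|&\lesssim\max\{|f_x(y)-f_x(y')|:y,y'\in B(x,4t)\}+h\,d(y,y')/t.
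\end{align*}
\item[(c)] Suppose that $f\colon Z\to\R^n$ satisfies $|f(y)-f(y')|\leq Lt$ whenever $d(y,y')\leq3t$. Then there is $\tilde f$ with $|\tilde f-f|\leq Lt$ and $|\tilde f(y)-\tilde f(y')|\lesssim L\,d(y,y')$ whenever $d(y,y')\leq t$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), color a maximal $t/8$-separated set with boundedly many colors, so that points of equal color are more than $2t$ apart. Take one coordinate $\sum_x\max\{0,t/4-d(x,\cdot)\}$ for each color. For (b), color $P$ so that points of equal color are more than $8t$ apart, and take one block $\sum_x\chi_xf_x$ for each color. Here $\chi_x$ is a $1/t$-Lipschitz cutoff that equals $1$ on $B(x,2t)$ and $0$ off $B(x,3t)$. For (c), let $\tilde f=\sum_{x\in P}\phi_xf(x)$, where $(\phi_x)$ is a partition of unity subordinate to the balls $B(x,2t)$ with Lipschitz constants $\lesssim1/t$.
\end{proof}

\subsection{Homogeneous groups}\label{sec:groups}
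Every grading with weights $w\geq1$ admits a homogeneous metric \cite{HS}. All such metrics are comparable to $\|g^{-1}g'\|$, where
\begin{equation}\label{eq:gauge}
\Big\|\exp\sum_w\xi_w\Big\|=\sum_w|\xi_w|^{1/w},\qquad \xi_w\in V_w.
\end{equation}
If $G$ is not twisted, it is the direct product of $V_1$ and $G'=\exp\bigoplus_{w>1}V_w$. Dividing the weights of $G'$ by the smallest of them shows that $G'$ is a snowflake of a doubling space. Thus $G$ embeds, by Assouad's theorem.

\subsection{Definable sets}\label{sec:definable}
An \emph{o-minimal structure} is a collection of subsets of the spaces $\R^n$, called \emph{definable}, that contains the semialgebraic sets, is closed under Boolean operations, products and projections, and whose members in $\R$ are finite unions of points and intervals. A map is definable if its graph is. The structure is \emph{polynomially bounded} if every definable $f\colon\R\to\R$ is $O(t^n)$ as $t\to+\infty$, for some $n$. We fix such a structure. Examples are the semialgebraic sets, the globally subanalytic sets, and the structure generated by the latter and all real powers \cite{Miller}.

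A family of sets or maps is definable if it is definable jointly with its parameter, which we usually suppress. We use the following facts freely; see \cite{vdD,vdDM}. Sets described by first-order formulas are definable, and choices can be made definably. Definable sets decompose into finitely many cells, on which given definable functions are $C^p$. Taking the closure does not increase the dimension, and the boundary of a definable subset of $\R^k$ has dimension less than $k$. The sets of a definable family have boundedly many components, and these form a definable family. We always take $\hd$ to be symmetric.

A compact subanalytic subset of an analytic sub-Riemannian manifold is doubling and tame. Indeed, by \cite[Theorems 1, 2 and 4]{NSW}, $d$ is locally doubling and locally comparable to
\[ \inf\Big\{t:\ y=\exp\Big(\sum_{|I|\leq\ell}c_IX_I\Big)x \text{ with } |c_I|\leq t^{|I|}\Big\}, \]
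where the $X_I$ are the iterated brackets. Take $\hd$ to be a multiple of this subanalytic function near the diagonal, and a constant elsewhere.

For a finite set $R\subset(0,\infty)$ containing $1$, put
\[ \eta(s)=\max_{r\in R}\min\{s/r,\ r/s\}. \]
So $\eta(s)$ is small when $s$ is far from all the \emph{exceptional scales} $r\in R$. The next three lemmas are proved in the Appendix. The case $k=0$ is allowed.

\begin{lem}\label{lem:cube}
Consider finitely many definable families of functions $f$ on $(0,1)^k$, with a common parameter, and let $\e>0$. For each value of the parameter there is a cube of side $\gtrsim_\e1$ on which each $f$ either vanishes identically or satisfies $|f(x)/f(x')-1|\leq\e$ for all $x,x'$.
\end{lem}

\begin{lem}\label{lem:regular}
Consider finitely many definable families of functions $f(x,s)$ on $(0,1)^k\times(0,\infty)$, with a common parameter, and let $p\geq1$ be an integer. There are $C,\e>0$, a finite set $\Lambda$ of exponents of definable power functions, and definable families of cubes $Q$ of side $1/C$ and of sets $R$ with $\#R\leq C$, such that the following holds on $Q\times I$ for each $f$ and each component $I$ of $\{\eta<1/C\}$.
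\begin{enumerate}
\item $f$ is $C^p$, and either $f\equiv0$ or $f/(as^\lambda)\simeq1$ for some $a\neq0$ and $\lambda\in\Lambda$.
\item $|\partial_x^\alpha f|\lesssim|f|$ for $|\alpha|\leq p$.
\item If the family $f$ is uniformly bounded, then $|s\,\partial_sf|\lesssim\eta(s)^\e$.
\end{enumerate}
\end{lem}

We call $s$ \emph{regular} if $\eta(s)<1/C$. Every $s>0$ lies between two regular scales comparable to it.

\begin{lem}\label{lem:nolog}
Consider a definable family of functions $f$ on $(0,\infty)$, and let $w\in\R$ and $C\geq1$. If $n_0$ is large enough, there are no member $f$ and no $a\neq0$ such that $C^{-1}\leq f(2^n)/(an2^{wn})\leq C$ for $n=1,\dots,n_0$.
\end{lem}

\section{Construction of charts}\label{sec:charts}

In this section and the next, $X$ is a doubling tame space and $1\leq k\leq\dim X$. A \emph{family of charts} is a definable family of maps $\varphi\colon(0,1)^k\to X$, each with a \emph{scale} $r>0$, such that for a fixed $\beta\in(0,1]$
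\begin{equation}\label{eq:chart}
r|u-u'|\lesssim d(\varphi(u),\varphi(u'))\lesssim r|u-u'|^\beta.
\end{equation}

Let $E=[0,1]^k$, and consider a definable family of continuous injections $E\to(X,d)$. We identify $E$ with its image, so that $E$ carries a family of metrics $d$ inducing its usual topology. Call $Y$ \emph{thin} if it is closed, $\partial E\subset Y\subset E$ and $\dim Y<k$. The goal of this section is to show that charts of a prescribed scale exist away from a thin set.

\begin{prop}\label{prop:charts}
There is a family of charts with values in $E$ that has the following property. For every definable family of functions $r\colon E\to(0,\infty)$, possibly with additional parameters, there are a constant $K$ and a definable family of thin sets $Y$ such that, whenever $\dist(x,Y)\geq Kr(x)$, some chart has scale $r(x)$ and satisfies $r\leq2r(x)$ on its image.
\end{prop}

\subsection{The diameter metric}
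Let $d_*(x,y)$ be the infimum of the $d$-diameters of the connected subsets of $E$ containing $x$ and $y$. This is a metric with $d_*\geq d$. It induces the same topology, and its open balls are connected. The sets $\{\hd(x,\cdot)\leq t\}$ have at most $N_0$ components, for a fixed $N_0$, and each component has $d_*$-diameter at most $2t$. Hence $d_*$ is uniformly doubling. Moreover, $d_*(x,y)$ is comparable to the infimum of those $t$ for which $x$ and $y$ lie in one component of $\{\hd(x,\cdot)\leq t\}$. After increasing $\kappa$, we therefore have a symmetric definable $\hd_*$ with $d_*\leq\hd_*\leq\kappa d_*$.

\begin{lem}\label{lem:harnack}
For every definable family of functions $g\colon E\to(0,\infty)$ there are $c>0$ and a definable family of thin sets $Y$ such that $\frac12g(x)\leq g(y)\leq2g(x)$ whenever $d_*(x,y)<c\dist_*(x,Y)$.
\end{lem}

\begin{proof}
It suffices to prove the upper bound, which can then be applied to $1/g$ as well. Put
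\[ \rho(x)=\inf\{\hd_*(x,y):g(y)\geq2g(x)\}\in[0,\infty]. \]
For a large constant $K$, let $S$ be the set of $x$ such that $0<\rho(x)<\infty$ and $\rho(y)\geq\rho(x)/2$ whenever $\hd_*(x,y)\leq K\rho(x)$. Let $Y$ be the closure of the union of $\partial E$, $\partial S$ and the set of discontinuities of $g$. It is enough to show that $\dist_*(x,Y)\leq4K\rho(x)$ for all $x$.

First let $x\in S$, and suppose that $\dist_*(x,Y)>2K\rho(x)$. The open $d_*$-ball of radius $2K\rho(x)$ about $x$ is connected and misses $\partial S$, so it lies in $S$. If $\hd_*(x,y)\leq K\rho(x)$, then $\rho(y)\leq2\rho(x)$, since otherwise $x$ would violate the condition $y\in S$. From every such $y$ we can thus double $g$ by a step of length at most $3\rho(x)$. The function
\[ G(t)=\sup\{g(y):\hd_*(x,y)\leq t\rho(x)\} \]
is finite for $t\leq K$, by continuity. Taking $n$ steps gives
\[ G(4\kappa n)\geq2^nG(n)\quad\text{for all integers }1\leq n\leq K/(4\kappa). \]
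The functions $G$, with infinite values replaced by $0$, form a definable family that does not depend on $K$. By Lemma \ref{lem:regular}, $G(4\kappa n)\leq CG(n)$ whenever $[n,4\kappa n]$ consists of regular scales. Such an $n$ with $2^n>C$ exists below a fixed bound. For large $K$ this is a contradiction. So $\dist_*(x,Y)\leq2K\rho(x)$ on $S$.

Now let $x_0$ be any point with $\rho(x_0)<\infty$. As long as $x_i\notin S$ and $\rho(x_i)>0$, choose $x_{i+1}$ with $d_*(x_i,x_{i+1})\leq K\rho(x_i)$ and $\rho(x_{i+1})<\rho(x_i)/2$. The sequence stays within $2K\rho(x_0)$ of $x_0$. It stops in $S$, stops at a zero of $\rho$, or converges. In the last two cases the final point is a discontinuity of $g$. In all cases $\dist_*(x_0,Y)\leq4K\rho(x_0)$.
\end{proof}

\subsection{Boxes}
Given $x\in E$, $r>0$ and $a_1,\dots,a_k>0$, let $S_k=\{\hd_*(x,\cdot)\leq r\}$. For $j=k,\dots,1$, let $S_{j-1}\subset\R^{j-1}$ be the set of points over which the fiber of $S_j$ contains an open interval of length $a_j$. If $S_0\neq\emptyset$, definable choice gives an injection $\varphi\colon(0,1)^k\to S_k$ of the form
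\begin{equation}\label{eq:box}
\varphi(u)_j=a_ju_j+q_j(u_{<j}).
\end{equation}
We call $\varphi$ a \emph{box}. The boxes form one definable family, with $x,r,a_1,\dots,a_k$ among its parameters.

\begin{lem}\label{lem:upper}
There are $C_1\geq1$, $\beta\in(0,1]$ and a definable family of cubes $Q_1$ of side $\simeq1$ such that every box satisfies $d_*(\varphi(u),\varphi(u'))\leq C_1r|u-u'|^\beta$ on $Q_1$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:regular} to
\[ \Omega(u,t)=\sup\{\hd_*(\varphi(u),\varphi(u'))/r:|u'-u|\leq t\}. \]
Let $Q_1$ be the resulting cube and put $W(t)=\sup_{Q_1}\Omega(\cdot,t)\leq2\kappa$. Fix $\tau>0$, and let $t$ be less than the side of $Q_1$. The image of the concentric cube of diameter $t$ is covered by $\lesssim_\tau1$ sets of the form $\{\hd_*(y,\cdot)\leq\tau W(t)r\}$. Apply Lemma \ref{lem:cube} to the indicator functions of their preimages, after rescaling. One preimage contains a Euclidean ball of radius $c(\tau)t$. At its center $u$ we have $\Omega(u,t')\leq2\kappa\tau W(t)$ for all $t'<c(\tau)t$. Choose such a $t'$ that is regular and comparable to $c(\tau)t$. By Lemma \ref{lem:regular}(1), $W(t')\lesssim\tau W(t)$, with a constant independent of $\tau$. Taking $\tau$ small, we get $W(ct)\leq W(t)/2$ for a fixed $c>0$. Hence $W(t)\lesssim t^\beta$.
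\end{proof}

The next lemma shows that a lower bound at a single scale propagates to all scales.

\begin{lem}\label{lem:lower}
There are $b>0$ and a definable family of cubes $Q_2\subset Q_1$ of side $\simeq1$ with the following property. If $\sigma>0$ and a box satisfies
\begin{equation}\label{eq:noncollapse}
u,u'\in Q_1,\quad\hd_*(\varphi(u),\varphi(u'))\leq\sigma r\quad\Longrightarrow\quad|u-u'|\leq b,
\end{equation}
then $d(\varphi(u),\varphi(u'))\gtrsim\sigma r|u-u'|$ on $Q_2$.
\end{lem}

\begin{proof}
Treat $b\in(0,1)$ as a parameter for now. For $u\in Q_1$ and $s>0$, consider the points $u'\in Q_1$ with $|u'-u|\leq b$ and $\hd(\varphi(u),\varphi(u'))\leq sr$. Choose one of them, $u+v(u,s)$, definably and so that $|v|$ is at least half the supremum of $|u'-u|$. Lemma \ref{lem:regular}, applied to the components of $v$, gives a cube $Q\subset Q_1$ and constants independent of $b$.

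Let $s$ be regular, with $v(\cdot,s)\not\equiv0$ on $Q$. Then some component $v_i$ has constant sign on $Q$, and $|v_i|\simeq|v|\simeq V$ there for a number $0<V\leq1$. Start at the center $u^0$ of $Q$, and let $u^{l+1}=u^l+v(u^l,s)$ until the first $n$ with $u^n\notin Q$. The $i$th coordinate moves monotonically. Therefore $nV\simeq1$, and $|u^n-u^0|\geq c_1$, where $c_1$ is half the side of $Q$.

All the points $\varphi(u^l)$ lie in $\{\hd(\varphi(u^0),\cdot)\leq\kappa nsr\}$, which has at most $N_0$ components. Suppose that $2\kappa^2ns\leq\sigma$. By \eqref{eq:noncollapse}, the $u^l$ are then covered by $N_0$ sets of diameter at most $b$. Consecutive points are at most $b$ apart, so $c_1\leq2N_0b$. We fix $b<c_1/(2N_0)$ and conclude that $ns\gtrsim\sigma$. Thus $|v(\cdot,s)|\lesssim s/\sigma$ on $Q$ for all regular $s$.

Let $Q_2\subset Q$ have diameter at most $b$. For distinct $u,u'\in Q_2$, choose a regular $s\geq\hd(\varphi(u),\varphi(u'))/r$ comparable to this number. Then $|u-u'|\leq2|v(u,s)|\lesssim s/\sigma$.
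\end{proof}

\subsection{Proof of Proposition \ref{prop:charts}}
We will choose constants $0<\sigma_1<\dots<\sigma_k$ that do not depend on the function $r$. The charts are the boxes satisfying \eqref{eq:noncollapse} with $\sigma=\sigma_1$, restricted to $Q_2$ and reparametrized by the unit cube. They satisfy \eqref{eq:chart} by Lemmas \ref{lem:upper} and \ref{lem:lower}.

For $y$ in the interior of $E$ put
\[ g_j(y)=\sup\{y_j'-y_j:\ y'\in E,\ y'_{<j}=y_{<j},\ \hd_*(y,y')\leq2\kappa\sigma_jr(y)\}>0, \]
and put $g_j=1$ on $\partial E$. Apply Lemma \ref{lem:harnack} to $r,g_1,\dots,g_k$. We obtain $Y$ and $K$ such that, if $\dist(x,Y)\geq Kr(x)$, all these functions stay within a factor $2$ of their values at $x$ on the set $B=\{\hd_*(x,\cdot)\leq r(x)\}$, and $B$ misses $\partial E$. Fix such an $x$, and write $r=r(x)$ and $g_j=g_j(x)$. Then:
\begin{enumerate}
\item[(i)] If $y,y'\in B$, $y_{<j}=y'_{<j}$ and $d_*(y,y')\leq\sigma_jr$, then $|y_j-y_j'|\leq2g_j$.
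\item[(ii)] For each $y\in B$ there is $y'\in E$ with $y'_{<j}=y_{<j}$, $y_j'\geq y_j+g_j/4$ and $d_*(y,y')\leq4\kappa\sigma_jr$.
\end{enumerate}

Let $B_j=\{\hd_*(x,\cdot)\leq(2\kappa)^{j-k}r\}$ for $0\leq j\leq k$, and let $\pi_j$ be the projection to the first $j$ coordinates. If $\sigma_j$ is small, then from any $y\in B_{j-1}$ we can take $\simeq1/\sigma_j$ steps as in (ii) without leaving $B_j$. The fiber of $\pi_j(B_j)$ over $y_{<j}$ therefore contains $\simeq1/\sigma_j$ points with gaps at least $g_j/4$. It has boundedly many components, so it contains an interval of length
\[ a_j=c_2g_j/\sigma_j, \]
provided that $\sigma_j\leq\sigma_0$. The constants $c_2$ and $\sigma_0$ depend only on the family $\hd_*$. For these $a_j$, downward induction gives $\pi_j(B_j)\subset S_j$. Hence $S_0\neq\emptyset$, and we have a box $\varphi$ with image in $B$.

Choose $\sigma_k,\dots,\sigma_1$, in this order, so that
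\[ \sigma_k\leq\sigma_0,\qquad 2k\sigma_k/c_2\leq b,\qquad \sigma_j+C_1(2\sigma_j/c_2)^\beta\leq\sigma_{j+1}. \]
To verify \eqref{eq:noncollapse}, let $u,u'\in Q_1$ with $d_*(\varphi(u),\varphi(u'))\leq\sigma_1r$, and put
\[ u^j=(u_1,\dots,u_j,u'_{j+1},\dots,u'_k)\in Q_1. \]
Suppose that $d_*(\varphi(u),\varphi(u^{j-1}))\leq\sigma_jr$, as is the case for $j=1$. By \eqref{eq:box} and (i), $|u_j-u_j'|\leq2\sigma_j/c_2$. If $j<k$, Lemma \ref{lem:upper} then gives $d_*(\varphi(u),\varphi(u^j))\leq\sigma_{j+1}r$. By induction, $|u-u'|\leq b$. \qed

\section{Bi-Lipschitz embedding of charts}\label{sec:embedding}

The hypothesis on weak tangents enters only through the following proposition.

\begin{prop}\label{prop:key}
Suppose that $X$ satisfies condition (3) of Theorem \ref{thm:main}. For every family of charts $\varphi$ there is a definable family of cubes $Q$ of side $\simeq1$ such that the sets $\varphi(Q)$ embed uniformly.
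\end{prop}

We pull back $d/r$ and $\hd/r$ to $(0,1)^k$ and call them $d$ and $\hd$ again. Thus
\begin{equation}\label{eq:holder}
|x-y|\lesssim d(x,y)\lesssim|x-y|^\beta.
\end{equation}
Fix an integer $p\geq(k+2)/\beta$.

We apply Lemma \ref{lem:regular} three times. Each time we pass to a smaller cube $Q$ and add the new exceptional scales to $R$. We also replace $Q$ by $\frac12Q$ after each step, so that earlier estimates remain valid in a fixed neighborhood of the current cube. A statement holds \emph{for deep $s$} if it holds for all $s<1$ with $\eta(s)$ below a positive threshold. The threshold may depend on previously fixed numbers, such as $A$ below, but not on the parameter of the family. Since $1\in R$, deep scales are small.

\subsection{Polynomial coordinates}

\begin{lem}\label{lem:shifts}
There are $Q$, $R$, numbers $a_j(s)$ and maps $\psi_j(\cdot,s)$, $1\leq j\leq k$, all definable, such that the following holds on $Q$ for deep $s$.
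\begin{enumerate}
\item $s^{1/\beta}\lesssim a_j(s)\lesssim s$. On each interval of deep scales, $a_j(s)/a_j(t)\simeq(s/t)^{w_j}$ for an exponent $w_j$ from a fixed finite set.
\item If $x_{<j}=y_{<j}$ and $\hd(x,y)\leq s$, then $|x_j-y_j|\lesssim a_j(s)$.
\item $\psi_j(\cdot,s)$ preserves the first $j-1$ coordinates and adds $a_j(s)$ to the $j$th. Moreover, $d(x,\psi_j(x,s))\lesssim s$ and $\|\psi_j(\cdot,s)-\mathrm{id}\|_{C^{4p}}\lesssim s$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:regular} to
\[ \alpha_j(x,s)=\sup\{y_j-x_j:\ y_{<j}=x_{<j},\ \hd(x,y)\leq s\}. \]
Put $a_j(s)=c\,\alpha_j(x_0,s)$, where $x_0$ is the center of the resulting cube and $c$ is a small constant. Then (1) and (2) follow from Lemma \ref{lem:regular}(1) and \eqref{eq:holder}.

Let $N_1$ bound the number of components of the sets
\[ T(x,t)=\{y_j:\ y_{<j}=x_{<j},\ \hd(x,y)\leq t\}. \]
Starting at $x$, take $N_1$ steps, each realizing at least half of $\alpha_j(\cdot,s)$. This gives $N_1+1$ points of $T(x,\kappa N_1s)$ with gaps $\gtrsim\alpha_j(x_0,s)$. Two of them lie in one component. So, if $c$ is small, this set contains a closed interval of length $a_j(s)$. It follows that the function
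\[ h_j(y,s)=\inf\{\hd(y,y'):\ y'_{<j}=y_{<j},\ y'_j=y_j+a_j(s)\}>0 \]
is $\lesssim s$ at some point within distance $\lesssim s$ of any given $x\in Q$.

Let $\psi_j(y,s)$ be a definable choice of $y'$ that realizes this infimum up to a factor $2$. Apply Lemma \ref{lem:regular} to $h_j$ and to the components of $\psi_j-\mathrm{id}$. On the new cube all values of $h_j(\cdot,s)$ are comparable, so $h_j\lesssim s$ everywhere. Now \eqref{eq:holder} and Lemma \ref{lem:regular}(2) give (3).
\end{proof}

\begin{lem}\label{lem:coords}
For $x\in Q$ and deep $s$ there are polynomial maps $\Phi_{x,s}\colon\R^k\to\R^k$ and $m_{x,s}\colon\R^k\times\R^k\to\R^k$, of bounded degree and with definable coefficients, such that $\Phi_{x,s}(0)=x$ and
\begin{equation}\label{eq:triangular}
\Phi_{x,s}(u)_j=a_j(s)u_j+q_j(u_{<j}).
\end{equation}
For each $A\geq1$ the following holds for deep $s$.
\begin{enumerate}
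\item If $|u|\leq A$, then $d(x,\Phi_{x,s}(u))\lesssim_As$.
\item If $d(x,y)\leq As$, then $|\Phi_{x,s}^{-1}(y)|\lesssim_A1$.
\item If $|u|,|v|\leq A$ and $y=\Phi_{x,s}(u)$, then $|\Phi_{x,s}^{-1}\Phi_{y,s}(v)-m_{x,s}(u,v)|\leq s$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: We interpolate the iterates of $\psi=\psi_j(\cdot,s)$.} Put $\Delta^0=\mathrm{id}$ and $\Delta^{i+1}=\Delta^i\circ\psi-\Delta^i$. With $v=\psi-\mathrm{id}$ we have $g\circ\psi-g=\int_0^1dg(\mathrm{id}+tv)\,v\,dt$. So each difference costs one derivative and gains a factor $s$, and $\|\Delta^i\|_{C^{2p+1}}\lesssim s^i$ for $i\leq p+1$. For real $u$ define
\[ \gamma_j(x,u)=\sum_{i=0}^p\binom ui\Delta^i(x). \]
This map preserves the first $j-1$ coordinates of $x$ and adds $a_j(s)u$ to the $j$th. As a function of $(x,t)$, where $t=su$ is bounded, it has bounded derivatives up to order $2p+1$.

By Newton's formula, $\gamma_j(x,n)=\psi^n(x)$ for $n=0,\dots,p$, and $\gamma_j(x,p+1)=\psi^{p+1}(x)-\Delta^{p+1}(x)$. So the function $u\mapsto\psi(\gamma_j(x,u))-\gamma_j(x,u+1)$ is $O(s^{p+1})$ at $u=0,\dots,p$. Its derivative of order $p+1$ is also $O(s^{p+1})$. By Lagrange interpolation, the function is $O_A(s^{p+1})$ on $[-A,A]$. With \eqref{eq:holder}, this gives, for deep $s$,
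\begin{equation}\label{eq:unitstep}
d(\gamma_j(x,u),\gamma_j(x,u+1))\leq Cs\qquad(|u|\leq A),
\end{equation}
where $C$ does not depend on $A$. Let $N_2$ bound the number of components of the sets $\{u:\hd(x,\gamma_j(x,u))\leq t\}$. For $t=\kappa CN_2s$ this set contains $0,1,\dots,N_2$, hence an interval $[n,n+1]$ with $0\leq n<N_2$. Using \eqref{eq:unitstep} again, we obtain
\begin{equation}\label{eq:curve}
d(x,\gamma_j(x,u))\lesssim_As\qquad(|u|\leq A).
\end{equation}

\emph{Step 2: We compose these curves.} For $u\in\R^k$ put $x^0=x$, $x^j=\gamma_j(x^{j-1},u_j)$ and $\Gamma_x(u)=x^k$. Then $\Gamma_x$ has the form \eqref{eq:triangular} with smooth $q_j$, and it satisfies (1) by \eqref{eq:curve}. Conversely, let $d(x,y)\leq As$. Choose $u_1,\dots,u_k$ successively so that $x^j$ and $y$ agree in the first $j$ coordinates. If $d(x^{j-1},y)\lesssim_As$, then $|u_j|\lesssim_A1$ by Lemma \ref{lem:shifts}(1),(2), and so $d(x^j,y)\lesssim_As$. Thus $y=\Gamma_x(u)$ with $|u|\lesssim_A1$.

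\emph{Step 3: We pass to polynomials.} Let $\Phi_{x,s}$ be the Taylor polynomial of $\Gamma_x$ of degree $p$ at $0$. As a function of $(x,su)$, with $su$ small, $\Gamma_x(u)$ has bounded derivatives up to order $2p+1$. Hence $|\Phi_{x,s}(u)-\Gamma_x(u)|\lesssim_As^{p+1}$ for $|u|\leq A$, and (1) follows from \eqref{eq:holder}. When \eqref{eq:triangular} is solved one coordinate at a time, each coordinate magnifies a small error by a factor $\lesssim_As^{-1/\beta}$. By the choice of $p$, for deep $s$,
\begin{equation}\label{eq:stable}
|u|\leq A,\quad|y-\Phi_{x,s}(u)|\leq As^{p+1}\quad\Longrightarrow\quad|\Phi_{x,s}^{-1}(y)-u|\leq s.
\end{equation}
Together with Step 2, this proves (2).

Finally, let $P$ be the Taylor polynomial of degree $p$ at $0$ of the map $\Psi(u,v)=\Phi_{\Phi_{x,s}(u),s}(v)$, and put $m_{x,s}=\Phi_{x,s}^{-1}\circ P$. This is a polynomial of degree at most $p^k$. As a function of $(su,sv)$, $\Psi$ has bounded derivatives up to order $p+1$, so $|P-\Psi|\lesssim_As^{p+1}$ for $|u|,|v|\leq A$. By (1) and (2), $|\Phi_{x,s}^{-1}\Psi(u,v)|\lesssim_A1$. Now (3) follows from \eqref{eq:stable}.
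\end{proof}

\subsection{Limit groups}
Put $D_{x,s}=\Phi_{x,s}^{-1}\circ\Phi_{x,s/2}$, and let $\Theta(x,s)$ be the vector of coefficients of the pair $(m_{x,s},D_{x,s})$. By Lemma \ref{lem:coords} these polynomials are bounded on the unit ball, so $\Theta$ is bounded for deep $s$. Extend it by $0$ to the other scales and apply Lemma \ref{lem:regular} for the last time. For deep $s$ we get
\begin{equation}\label{eq:slow}
|\nabla_x\Theta|\lesssim1,\qquad|s\,\partial_s\Theta|\lesssim\eta(s)^\e.
\end{equation}
After one more halving, the cubes $Q$ and the sets $R$ are now fixed.

Let $\K$ be the set of all limits of sequences $\Theta(x_i,s_i)$ with $x_i\in Q$, $s_i<1$ and $\eta(s_i)\to0$, where the parameter of the family may vary with $i$. The set $\K$ is compact and definable.

\begin{lem}\label{lem:limit}
Suppose that $\Theta(x_i,s_i)\to\Theta=(m,D)$ along such a sequence.
\begin{enumerate}
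\item $G=(\R^k,m)$ is a homogeneous group with identity $0$ and $D=\delta_{1/2}$. Its weights lie in a fixed finite set. The maps $\exp$ and $\log$, the projections onto the layers, and the gauge \eqref{eq:gauge} formed with the Euclidean norm are continuous and definable jointly in $\Theta\in\K$ and their argument.
\item Let $y_i=\Phi_{x_i,s_i}(u_i)$ and $y_i'=\Phi_{x_i,s_i}(u_i')$, where $u_i\to u$ and $u_i'\to u'$. Then $\Theta(y_i,s_i)\to\Theta$ and $\Phi_{y_i,s_i}^{-1}(y_i')\to u^{-1}u'$. Every limit point of $d(y_i,y_i')/s_i$ is $\simeq\|u^{-1}u'\|$, with constants independent of the sequences.
\item $G$ is not twisted.
\end{enumerate}
\end{lem}

\begin{proof}
We drop the index $i$. If $d(x,y)=O(s)$ and $n$ is a fixed integer, then $\Theta(y,2^ns)\to\Theta$ by \eqref{eq:slow}. Write $y\cdot u=\Phi_{y,s}(u)$. For such $y$ and bounded $u,v$, Lemma \ref{lem:coords} gives
\begin{equation}\label{eq:action}
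(y\cdot u)\cdot v=y\cdot(m(u,v)+o(1)),\qquad\Phi_{y,s/2}(u)=y\cdot(Du+o(1)).
\end{equation}
Computing $((x\cdot u)\cdot v)\cdot v'$ in two ways shows that $m$ is associative, and $0$ is an identity. By Lemma \ref{lem:coords}(2), $x=(x\cdot u)\cdot v$ for a bounded $v$, so every $u$ has a right inverse. Thus $G$ is a Lie group. Comparing \eqref{eq:action} at the scales $s$ and $s/2$ gives $Dm(u,v)=m(Du,Dv)$.

Pass to a subsequence on which the exponents $w_j$ of Lemma \ref{lem:shifts} are constant. The map $D$ is triangular, with diagonal entries $\lambda_j=\lim a_j(s/2)/a_j(s)$. For every $n$ we have $\lambda_j^n=\lim a_j(2^{-n}s)/a_j(s)\simeq2^{-nw_j}$. Hence $\lambda_j=2^{-w_j}$, and $D$ is an automorphism. Iterating $\psi_j$ $n$ times gives $na_j(s)\lesssim a_j(Cns)\simeq n^{w_j}a_j(s)$, so $w_j\geq1$.

The differential $L$ of $D$ at $0$ has the eigenvalues $2^{-w_j}$. If it were not diagonalizable, there would be a vector $\xi$ and a functional $\xi^*$ with $\xi^*(L^n\xi)=n2^{-nw_j}$ for some $j$ and all $n$. But the functions
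\[ t\mapsto\xi^*\big(d(\Phi_{x,s}^{-1}\Phi_{x,s/t})(0)\,\xi\big) \]
belong to a definable family, and their values at $t=2^n$ converge to $\xi^*(L^n\xi)$. This contradicts Lemma \ref{lem:nolog}. So the eigenspaces of $L$ grade the Lie algebra, and $G$ is a homogeneous group with $D=\delta_{1/2}$.

The projections onto the layers are polynomials in $L$. By \eqref{eq:triangular}, $m(u,v)_j-v_j$ depends only on $u$ and $v_{<j}$. So the $j$th component of a right-invariant vector field depends only on the earlier coordinates. Successive integration shows that $\exp\xi$ is a polynomial in $\xi$ and the coefficients of $m$. Since $G$ is nilpotent, $\exp$ is a diffeomorphism, and $\log$ is jointly continuous by the implicit function theorem. This proves (1).

In (2), the points $\Phi_{y,s}^{-1}(y')$ are bounded, and by \eqref{eq:action} they converge to $v=u^{-1}u'$. Hence $\Phi_{y,2^ns}^{-1}(y')\to D^nv$ for each integer $n$. If $\|v\|\leq2^n$, then $|D^nv|\lesssim1$ by compactness of $\K$, and Lemma \ref{lem:coords}(1) gives $\limsup d(y,y')/s\lesssim2^n$. If $d(y,y')\leq2^ns$ along a subsequence, then $|D^nv|\lesssim1$ by Lemma \ref{lem:coords}(2), so $\|v\|\lesssim2^n$. This proves (2).

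Since $X$ is doubling, its rescalings by $1/(rs)$, based at $\varphi(x)$, subconverge to a weak tangent. Along a further subsequence, the maps $\varphi\circ\Phi_{x,s}$ converge on a countable dense subset of $G$. By (2) the limit is bi-Lipschitz, and it extends to $G$. As $\dim G=k\leq\dim X$, the hypothesis on $X$ gives (3).
\end{proof}

Polynomial boundedness turns this convergence into a power rate. In particular, the approximation by a group holds on balls much larger than $s$.

\begin{lem}\label{lem:rate}
There are $C,\e>0$ such that the following holds with $A=A(s)=\eta(s)^{-\e}$. For $x\in Q$ and deep $s$ there is $\Theta\in\K$ such that, whenever $y,y'\in Q$ and $\hd(x,y),\hd(x,y')\leq As$, the points $u=\Phi_{x,s}^{-1}(y)$ and $u'=\Phi_{x,s}^{-1}(y')$ of the group of $\Theta$ satisfy
\begin{gather}
C^{-1}\|u^{-1}u'\|-1/A\leq\hd(y,y')/s\leq C\|u^{-1}u'\|+1/A,\label{eq:rate1}\\
|\Phi_{y,s}^{-1}(y')-u^{-1}u'|\leq1/A,\qquad|\Theta(y,s)-\Theta|\leq1/A.\label{eq:rate2}
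\end{gather}
\end{lem}

\begin{proof}
Fix $C$ according to Lemma \ref{lem:limit}(2), and first let $A\geq1$ be a fixed number. The assertion holds for this $A$ when $\eta(s)$ is small enough. Otherwise we take a sequence of counterexamples with $\eta(s_i)\to0$ and $\Theta(x_i,s_i)\to\Theta$, and points $y_i,y_i'$ at which this $\Theta$ fails. Their coordinates are bounded by Lemma \ref{lem:coords}(2), and a convergent subsequence contradicts Lemma \ref{lem:limit}(2).

Let $t(A)>0$ be the supremum of the $t\leq1$ such that the assertion holds for $A$, for all parameters, whenever $s<1$ and $\eta(s)\leq t$. By Lemma \ref{lem:limit}(1), the function $t(A)$ is definable. Hence $t(A)>A^{-n}$ for some $n\geq1$ and all large $A$. Any $\e\leq1/n$ will do.
\end{proof}

We take $\e$ no larger than the exponent in \eqref{eq:slow}.

\subsection{Vertical and horizontal pairs}
Fix a small $\eta_0>0$, and let $\cS$ be the set of scales $s=2^{-i}<1$ with $\eta(s)\leq\eta_0$. In the next two proofs, implicit constants do not depend on $\eta_0$, and $o(1)$ denotes a quantity that tends to $0$ with $\eta_0$, uniformly in everything else. Between consecutive elements $r<r'$ of $R\cup\{0\}$ we have $\eta(s)=\max\{r/s,s/r'\}$. So $\cS$ consists of boundedly many \emph{runs} of consecutive dyadic scales, and
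\begin{equation}\label{eq:summable}
\sum_{s\in\cS}A(s)^{-\theta}=o(1)\qquad\text{for each fixed }\theta>0.
\end{equation}

For $\Theta\in\K$, write its group as $V_1\times G'$, as in Section \ref{sec:groups}. Let $h_\Theta$ and $\pi_\Theta$ be the two projections. They are homomorphisms, and $\|u\|=|h_\Theta(u)|+\|\pi_\Theta(u)\|$.

A pair $y,y'\in Q$ has dyadic \emph{scale} $s$ if $s/2<d(y,y')\leq s$. A map $F$ \emph{separates} the pair if $|F(y)-F(y')|\gtrsim d(y,y')$. By \eqref{eq:rate1}, there are $c_0,C_0>0$ such that, in the notation of Lemma \ref{lem:rate}, every pair of scale $s\in\cS$ satisfies
\[ 4c_0\leq\|u^{-1}u'\|\leq C_0. \]
For such a pair put $\omega(y,y')=|h_\Theta(\Phi_{y,s}^{-1}(y'))|$, where $\Theta$ is a point of $\K$ nearest to $\Theta(y,s)$. By uniform continuity, changing $\Theta\in\K$ or the argument of $h_\Theta$ by $o(1)$ changes this number by $o(1)$. We call the pair \emph{vertical} if $\omega(y,y')\leq c_0$ and \emph{horizontal} otherwise.

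\begin{lem}\label{lem:vertical}
If $\eta_0$ is small, there is a map from $Q$ to a Euclidean space, with bounded dimension and bounded Lipschitz constant, that separates all vertical pairs.
\end{lem}

\begin{proof}
Choose $\theta\in(0,1]$ so that every weight $w>1$ occurring in $\K$ is at least $1+\theta$. Fix $s\in\cS$ and $x\in Q$, and let $A=A(s)$ and $\Theta$ be as in Lemma \ref{lem:rate}. Give $G'$ the left-invariant Riemannian metric that agrees with the Euclidean one at $0$. The distance from $0$ to $g$ is $\lesssim\|g\|^{1+\theta}$ if $\|g\|\leq C_0$, and it is $\simeq1$ if $2c_0\leq\|g\|\leq C_0$. The metric is doubling at bounded scales. All of this is uniform over the compact set $\K$. Lemma \ref{lem:tools}(a), used at boundedly many scales, gives a bounded map $B\colon G'\to\R^n$ such that
\[ |B(g)-B(g')|\lesssim\|g^{-1}g'\|^{1+\theta} \]
for all $g,g'$, and $|B(g)-B(g')|\gtrsim1$ when $2c_0\leq\|g^{-1}g'\|\leq C_0$.

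On $\{\hd(x,\cdot)\leq As\}$ define $f_x=s\,B\circ\pi_\Theta\circ\Phi_{x,s}^{-1}$. Write $d=d(y,y')$. Since $\pi_\Theta$ is a homomorphism, \eqref{eq:rate1} gives
\begin{equation}\label{eq:flat}
|f_x|\lesssim s,\qquad|f_x(y)-f_x(y')|\lesssim s\,(d/s+1/A)^{1+\theta}.
\end{equation}
For a vertical pair of scale $s$, \eqref{eq:rate2} gives $|h_\Theta(u^{-1}u')|\leq2c_0$. Hence $\|\pi_\Theta(u^{-1}u')\|\geq2c_0$, and $f_x$ separates the pair.

Patch the maps $f_x$ by Lemma \ref{lem:tools}(b) with $t=As/(4\kappa)$. The cutoffs add an error $\lesssim d/A$, so \eqref{eq:flat} persists. Then apply Lemma \ref{lem:tools}(c) with $t=s/A$ and $L\simeq A^{-\theta}$, which changes the map by $o(1)s$. The result $F_s$ separates all vertical pairs of scale $s$, and for all pairs
\[ |F_s|\lesssim s,\qquad|F_s(y)-F_s(y')|\lesssim d\,\big((d/s)^\theta+A(s)^{-\theta}\big). \]

Fix a large integer $n_1$. For each residue class modulo $n_1$, add the maps $F_s$ over all $s=2^{-i}\in\cS$ with $i$ in that class. We use the first estimate for $s<d$ and the second for $s\geq d$. By \eqref{eq:summable}, each sum has Lipschitz constant $\lesssim1$. For a pair of scale $s$, the terms other than $F_s$ in the sum containing $F_s$ contribute $\lesssim s(2^{-\theta n_1}+o(1))$ to the difference. If $n_1$ is large and $\eta_0$ is small, the $n_1$ sums together separate all vertical pairs.
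\end{proof}

\begin{lem}\label{lem:horizontal}
If $\eta_0$ is small, there is a map from $Q$ to a Euclidean space, with bounded dimension and bounded Lipschitz constant, that separates all horizontal pairs except those of boundedly many scales.
\end{lem}

\begin{proof}
It suffices to treat one run. Let $s_1$ be its largest element and $s_0\geq0$ its infimum. Let $s=2^{-n}s_1$ belong to the run, and let $d(y,y')\leq s$. The points $v_i=\Phi_{y,2^is}^{-1}(y')$, $0\leq i\leq n$, are bounded and satisfy $v_{i+1}=D_{y,2^{i+1}s}(v_i)$.

Let $t$ minimize $\eta$ on $[s,s_1]$. By \eqref{eq:rate2} there is $\Theta=(m,D)\in\K$ within $1/A(t)$ of $\Theta(y,t)$. Integrating \eqref{eq:slow} from $t$ gives
\[ |\Theta(y,2^is)-\Theta|\lesssim1/A(2^is),\qquad0\leq i\leq n. \]
The maps $D$ and $D_{y,2^{i+1}s}$ vanish at $0$, so $|v_{i+1}-Dv_i|\lesssim|v_i|/A(2^{i+1}s)$. Put $\xi^i=2^i\log v_i$, using the group of $\Theta$, and let $L$ be the differential of $D$ at $0$. Since $\log$ is uniformly bi-Lipschitz on bounded sets,
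\[ |\xi^{i+1}-2L\xi^i|\leq\e_i|\xi^i|,\qquad\text{where }\sum_i\e_i=o(1). \]
The map $2L$ is the identity on $V_1$ and contracts the other layers. Using the norm $\sum_w|\xi_w|$, we see that $|\xi^i|\lesssim1$ for all $i$, and that the $V_1$-components of $\xi^n$ and $\xi^0$ differ by $o(1)$. Consequently $s_1|v_n|\lesssim s$. If the pair is horizontal of scale $s$, the $V_1$-component of $\xi^0$ has length at least $c_0-o(1)$, and so $s_1|v_n|\gtrsim s$.

For $x\in Q$ put $f_x=s_1\Phi_{x,s_1}^{-1}$ on $B(x,4s_1)$. Then $|f_x|\lesssim s_1$. For $y$ in this ball, the polynomial map $\Phi_{x,s_1}^{-1}\Phi_{y,s_1}$ and its inverse have bounded coefficients, by Lemma \ref{lem:coords}. Hence $|f_x(y)-f_x(y')|\simeq s_1|v_n|$. Patching by Lemma \ref{lem:tools}(b) with $t=s_1$ gives a map $f$ that separates all horizontal pairs of the run and satisfies
\[ |f(y)-f(y')|\lesssim\max\{d(y,y'),s_0\}\qquad\text{for all }y,y'\in Q. \]
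If $s_0>0$, apply Lemma \ref{lem:tools}(c) with $t=s_0$. The new map is Lipschitz and differs from $f$ by $O(s_0)$. It still separates the horizontal pairs of scale $s\geq Cs_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Fix $\eta_0$ as in the last two lemmas. The diameter of $(Q,d)$ is $\lesssim1$, so the pairs not covered by these lemmas have boundedly many scales. For each of these scales take the map of Lemma \ref{lem:tools}(a). Together with the maps of Lemmas \ref{lem:vertical} and \ref{lem:horizontal}, they form a bi-Lipschitz embedding of $(Q,d)$ with bounded constant and dimension.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The implication (1)$\Rightarrow$(2) is trivial. Corollary \ref{cor:surfaces} follows from the theorem and Section \ref{sec:definable}.

\subsection{Proof that (2) implies (3)}
Every weak tangent of $X$ admits a bi-Lipschitz embedding into an ultrapower of the given Banach space. The ultrapower is uniformly convex, hence reflexive. So it suffices to prove the following.

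\begin{lem}\label{lem:twisted}
A twisted group $G$ admits no bi-Lipschitz embedding into a reflexive Banach space.
\end{lem}

\begin{proof}
Let $f$ be such an embedding. We may assume that the target is separable. Choose $\xi\in V_1$ and $\zeta\in V_w$ with $[\xi,\zeta]\neq0$, and put $e_t=\exp(t\xi)$. The curves $t\mapsto f(ge_t)$ are Lipschitz, so by reflexivity they are integrals of their derivatives. Thus $f'(g)=\frac{d}{dt}f(ge_t)|_{t=0}$ exists almost everywhere and is bounded and measurable. Fix $n$, and let $h=\delta_\e(\exp\zeta)$. Then
\[ f(ghe_{n\e})-f(ge_{n\e})=f(gh)-f(g)+\int_0^{n\e}\big(f'(ghe_t)-f'(ge_t)\big)\,dt. \]
Take norms and average over $g$ in the unit ball. Right translation is continuous in $L^1_{\mathrm{loc}}$, so the integral contributes $o(\e)$ as $\e\to0$. Dividing by $\e$, we obtain
\[ \|\exp(e^{-n\ad\xi}\zeta)\|\lesssim\|\exp\zeta\|, \]
with a constant independent of $n$. This is impossible, since the $V_{w+1}$-component of $e^{-n\ad\xi}\zeta$ is $-n[\xi,\zeta]$.
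\end{proof}

\subsection{Proof that (3) implies (1)}
We show by induction on $k\leq\dim X$ that every definable family of subsets of $X$ of dimension at most $k$ embeds uniformly. For $k=0$ the sets have bounded cardinality, and (E1) applies. Let $k\geq1$.

\emph{Step 1: Reduction to closed cubes.} By cell decomposition, each set of the family is the union of a set of dimension less than $k$ and boundedly many images of injections $\iota\colon(0,1)^k\to X$, all in definable families. The set of discontinuities of $\iota$, as a map into $(X,d)$, is definable. It is also meager. Indeed, for each $n$ the separable space $X$ is covered by countably many sets $\{\hd(x,\cdot)\leq1/n\}$, and $\iota$ is continuous outside the boundaries of the preimages of all these sets. So the discontinuities form a set of dimension less than $k$. After decomposing once more, we may assume that $\iota$ is continuous. By (E1), (E3) and the induction hypothesis, it is enough to embed the sets $\iota([\tau,1-\tau]^k)$ uniformly, with $\tau$ as an additional parameter. We are thus in the setting of Section \ref{sec:charts}, and we must embed the spaces $(E,d)$ uniformly.

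\emph{Step 2: A thin set.} Take the charts $\varphi$ of Proposition \ref{prop:charts} and the cubes $Q$ of Proposition \ref{prop:key}. Let $\rho(x)$ be the supremum of the $t>0$ such that $\{\hd_*(x,\cdot)\leq t\}$ is contained in some $\varphi(Q)$, with $\rho(x)=0$ if there is none. This function is definable. It is finite, because $\varphi(Q)$ is open in $\R^k$ by invariance of domain and so differs from $E$.

Let $\varphi$ have scale $r$, and let $y$ be the image of the center of $Q$. A connected set that contains $y$ and leaves $\varphi(Q)$ meets $\varphi(\partial(\frac12Q))$. By \eqref{eq:chart} its diameter is $\gtrsim r$. Hence $\rho(y)\geq cr$ for a fixed $c>0$.

Apply Proposition \ref{prop:charts} to the functions $r=4(\rho+\e)/c$, with $\e>0$ as an additional parameter. We get $K$ and thin sets $Y_\e$. If $\dist(x,Y_\e)\geq Kr(x)$, there is a point $y$ with $r(y)\leq2r(x)$ and $\rho(y)\geq cr(x)$. The second inequality gives $r(y)>4r(x)$, a contradiction. Therefore
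\begin{equation}\label{eq:whitney}
\dist(x,Y_\e)\leq K'(\rho(x)+\e)\qquad\text{for all }x\in E,
\end{equation}
where $K'=4K/c$. By the induction hypothesis the sets $Y_\e$ embed uniformly, also with respect to $\e$.

\emph{Step 3: Whitney balls.} Let $P\subset E$ be finite, and choose $\e$ so that distinct points of $P$ are more than $4K'\e$ apart. We apply (E2) to the space $P\cup Y_\e$ and its subset $Y_\e$, with a constant $c'<\min\{1/2,1/(8\kappa^2K')\}$. Let $x\in P\setminus Y_\e$, $t=\dist(x,Y_\e)$ and $B=P\cap B(x,c't)$.

If $t\leq4K'\e$, then $B$ is a single point. Otherwise \eqref{eq:whitney} gives $\rho\geq t/(4K')$ on $B$. The set $\{\hd(x,\cdot)\leq\kappa c't\}\subset E$ contains $B$ and has at most $N_0$ components. On each of them $\hd_*\leq2\kappa^2c't<t/(4K')$. So $B$ is covered by $N_0$ sets $\varphi(Q)$. By Proposition \ref{prop:key} and (E1), the balls $B$ embed uniformly.

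By (E2) the sets $P$ embed uniformly, and by (E3) so do the spaces $E$. This completes the induction and the proof of Theorem \ref{thm:main}. \qed

\section{Sub-Riemannian manifolds}\label{sec:subriem}

Let $\F=\exp\ff$ carry its left-invariant Carnot--Carath\'eodory metric. For a subalgebra $\fh$, let $H=\exp\fh$ and give $H\backslash\F$ the metric
\begin{equation}\label{eq:quotient}
d(Ha,Hb)=\min_{\zeta\in\fh}d(\exp(\zeta)a,b).
\end{equation}
We use the following results of Mohsen \cite{Mohsen}. The set $\cG_x$ is compact, consists of subalgebras of codimension $\dim M$, and is invariant under dilations and under $\Ad(\F)$. If $x_i\to x$, $t_i\to0$ and $\ker e_{x_i,t_i}\to\fh$, then $(M,d/t_i,x_i)$ converges to $(H\backslash\F,d,H)$ in the pointed Gromov--Hausdorff sense.

\begin{proof}[Proof of Theorem \ref{thm:subriem}]
If $\fh$ is dilation-invariant, so is $\fn(\fh)$. The normalizer of $H$ is $N(H)=\exp\fn(\fh)$. The subset $H\backslash N(H)$ of $H\backslash\F$, with the restricted metric, is then a homogeneous group with Lie algebra $\fn(\fh)/\fh$. It is twisted exactly when \eqref{eq:bracket} fails. If this happens for some $\fh\in\cG_x$, then no compact neighborhood of $x$ embeds, by Lemma \ref{lem:twisted}.

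Conversely, suppose that some compact set does not embed. After enlarging it we may assume that it is subanalytic. By Theorem \ref{thm:main}, one of its weak tangents contains a bi-Lipschitz copy of a twisted group $G$. This weak tangent is unbounded, so its scales tend to $0$. We thus have a bi-Lipschitz map $f\colon G\to H\backslash\F$ for some $x$ and some $\fh\in\cG_x$.

The grading of $\ff$ induces a grading of its exterior powers. For a subspace $\mathfrak k\subset\ff$, let $\deg\mathfrak k$ be the highest degree of a nonzero component of its Pl\"ucker vector. This function takes finitely many values, is lower semicontinuous, and is invariant under dilations. Let $q$ be the maximum of $\deg(\Ad_{a^{-1}}\fh)$ over all $Ha\in f(G)$. After conjugating $H$ and translating in $G$, we may assume that $f$ maps the identity to $H$ and that $\deg\fh=q$.

As $t\to0$, the subalgebras $\fh_t=\delta_{1/t}\fh$ converge to a dilation-invariant $\fh_0\in\cG_x$, whose Pl\"ucker vector $\nu$ is homogeneous of degree $q$. The maps $f_t=\delta_{1/t}\circ f\circ\delta_t\colon G\to H_t\backslash\F$ are uniformly bi-Lipschitz. Write $f_t(g)=H_ta_t(g)$ with $a_t(g)$ bounded in $t$, and let $a(g)$ be the limit of $a_t(g)$ along a fixed ultrafilter as $t\to0$. The distance \eqref{eq:quotient} is continuous in $(\fh,a,b)$, so $g\mapsto H_0a(g)$ is bi-Lipschitz.

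By semicontinuity, $\deg(\Ad_{a(g)^{-1}}\fh_0)\leq q$. On the other hand, $\Ad_{a(g)^{-1}}\nu$ is the sum of $\nu$ and terms of higher degree. These terms must vanish, so $a(g)\in N(H_0)$. Thus $G$ admits a bi-Lipschitz embedding into $H_0\backslash N(H_0)$. If the latter group were not twisted, it would embed by Section \ref{sec:groups}, contrary to Lemma \ref{lem:twisted}. So \eqref{eq:bracket} fails for $\fh_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:subriem}]
(1) Let $\fh\in\cG_x$, and let $\tilde X_1,\dots,\tilde X_m$ be the analytic vector fields that the generators of $\ff$ induce on the $m$-dimensional manifold $H\backslash\F$. The kernel of the evaluation of $\ff$ at $Ha$ is $\Ad_{a^{-1}}\fh\in\cG_x$. For $i\neq j$, the fields $X_i$, $X_j$ and $[X_i,X_j]$ are linearly dependent at every point. This is a closed condition on the kernels, so the same holds for $\tilde X_i$, $\tilde X_j$ and $[\tilde X_i,\tilde X_j]$.

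Consider an open set on which every subfamily of the $\tilde X_i$ has constant rank. There $[\tilde X_i,\tilde X_j]$ lies in the span of $\tilde X_i$ and $\tilde X_j$. The fields are bracket generating, so they form a frame. By the Frobenius theorem there are local analytic coordinates $y_1,\dots,y_m$ with $\tilde X_iy_j=0$ for $i\neq j$.

The group $N(H)/H$ acts freely on $H\backslash\F$ from the left, and its infinitesimal generators $Z$ commute with every $\tilde X_i$. Hence $Z=\sum_jz_j(y_j)\partial_{y_j}$. For each $j$, the fields $z_j\partial_{y_j}$ form a nilpotent Lie algebra of analytic vector fields on an interval. Such an algebra is abelian, since every element is a constant multiple of any nonzero central element. So $[\fn(\fh),\fn(\fh)]\subset\fh$, and Theorem \ref{thm:subriem} applies.

(2) If \eqref{eq:bracket} fails, then $\fn(\fh)/\fh$ is nilpotent and nonabelian, so it has dimension at least $3$. Since $\fh$ has codimension $3$, it is an ideal. The weak tangent $H\backslash\F$ is then a nonabelian three-dimensional Carnot group, that is, the Heisenberg group. The converse follows from Lemma \ref{lem:twisted}.
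\end{proof}

\section{Appendix}

We derive Lemmas \ref{lem:cube}--\ref{lem:nolog} from the preparation theorem of van den Dries and Speissegger; see also \cite{Nowak}.

\begin{thm}[\cite{vdDS}]\label{thm:prep}
Let $f_1,\dots,f_l\colon\R^n\times\R\to\R$ be definable in a polynomially bounded o-minimal structure, and let $\e>0$. There is a finite partition of $\R^{n+1}$ into definable sets, on each of which
\[ f_i(y,t)=a_i(y)\,|t-\theta(y)|^{\lambda_i}\,U_i(y,t),\qquad t\neq\theta(y),\qquad|U_i-1|<\e. \]
The functions $\theta$, $a_i$, $U_i$ and $t\mapsto t^{\lambda_i}$ are definable.
\end{thm}

We refine the partition to a cell decomposition. The \emph{walls} are the functions $\theta$ and the functions of $y$ whose graphs bound the cells. The \emph{base functions} are the walls, the $a_i$, and the indicator functions of the projections of the cells to $\R^n$. All partially defined functions are extended by $0$.

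\begin{proof}[Proof of Lemma \ref{lem:cube}]
We may assume $\e<1$. We use induction on $k$, the case $k=0$ being trivial. Apply Theorem \ref{thm:prep} with $t=x_k$ and with $\e/10$ in place of $\e$. The induction hypothesis, for the base functions and a small $\e'$, gives a cube $Q'\subset(0,1)^{k-1}$ with center $x_0$. Choose $t_0\in(0,1)$ at distance at least $c$ from $0$, from $1$, and from the values of the walls at $x_0$. Here $c$ depends only on the number of walls. For a wall $\xi$ and $x\in Q'$,
\[ |\xi(x)-\xi(x_0)|\leq\e'|\xi(x_0)|\leq\e'(1+1/c)\,|t_0-\xi(x_0)|. \]
So $(t-\xi(x))/(t_0-\xi(x_0))=1+O(\e')$ on $Q'\times(t_0-\e',t_0+\e')$. For small $\e'$ this set lies in one cell, and any cube inside it has the required property.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:regular}(1) and (2)]
Apply Theorem \ref{thm:prep}, with $t=s$ and $\e=1/2$, to the functions $f$, $s\,\partial_sf$ and $\partial_x^\alpha f$ for $|\alpha|\leq p$. Refine the cells so that each $f$ is $C^p$ on each cell. Lemma \ref{lem:cube}, for the base functions and $\e=1/2$, gives a cube $Q$. Let $R$ consist of $1$ and the nonzero absolute values of the walls at the center of $Q$.

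Let $I$ be a component of $\{\eta<1/8\}$. Then $Q\times I$ meets the graph of no wall, so it lies in one cell. There $|s-\theta(x)|$ is comparable either to $s$ or to a constant. This proves (1), for $f$ and also for the listed derivatives. In particular, if $g=\partial_x^\alpha f$ with $|\alpha|<p$ and $s\in I$, then $\partial_{x_i}g(\cdot,s)$ is zero on $Q$ or has constant sign and comparable values. The mean value theorem gives $|\partial_{x_i}g|\lesssim\sup_Q|g(\cdot,s)|\lesssim|g|$, and (2) follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:nolog}]
Use Lemma \ref{lem:regular}(1) with $k=0$. If $n_0$ is large, some interval $[2^n,2^{n^2}]$ with $n$ large and $n^2\leq n_0$ consists of regular scales. Comparing the values of $f$ at its endpoints would give $n\,2^{(w-\lambda)(n^2-n)}\simeq1$ for some $\lambda$ in the finite set $\Lambda$. This fails for large $n$.
\end{proof}

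\begin{proof}[Proof of Lemma \ref{lem:regular}(3)]
Components $I$ whose endpoints have bounded ratio disappear when $C$ is increased, so we may ignore them. On the others, either $\partial_sf\equiv0$ or $s\,\partial_sf/(as^\lambda)\simeq1$. In the second case $|a|\int_Is^{\lambda-1}\,ds\lesssim1$, because $f$ is bounded. If $\lambda\neq0$, this gives $|a|\sup_Is^\lambda\lesssim1$, and hence $|s\,\partial_sf|\lesssim\eta(s)^{|\lambda|}$. If $\lambda=0$, then
\[ \big(f(x,2^ns_0)-f(x,s_0)\big)/(an)\simeq1\qquad\text{whenever }s_0,2^ns_0\in I. \]
Lemma \ref{lem:nolog}, with $x$ and $s_0$ as additional parameters, shows that the endpoints of $I$ then have bounded ratio. This proves (3).

Once the constants are fixed, (1)--(3) are first-order conditions on $Q$ and $R$. So $Q$ and $R$ can be chosen definably.
\end{proof}

\end{document}
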